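\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lessapprox}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}\ }
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Anomalous dissipation without forcing]{Unforced 3-D Navier--Stokes flows can dissipate anomalously, even arbitrarily close to a vortex sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\keywords{Anomalous dissipation, vanishing viscosity, vortex sheet, admissible weak solution, vortex dipole.}
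\subjclass[2020]{Primary 35Q30; Secondary 35Q31, 76F02, 76B47}

\begin{abstract}
We construct a finite-energy initial datum, independent of the viscosity, for which the three-dimensional incompressible Navier--Stokes equations on $\R^2\times\T$ dissipate anomalously \emph{with no external force}. Along a sequence of viscosities tending to zero, the solutions lose a fraction of their energy, as close to one as we wish, in a fixed time. They converge to a strictly dissipative admissible weak solution of the Euler equations.

Anomalous dissipation also occurs, in an arbitrarily short time, for an arbitrarily small $L^2$ perturbation of the flat vortex sheet.

We do not use convex integration. The fluid is stirred by dilute swarms of vortex dipoles in free flight.
\end{abstract}
\maketitle

\section{Introduction}

We study the limit $\nu\to0$ in the initial value problem
\begin{equation}\label{NS}
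\begin{cases}
\partial_t u+\operatorname{div}(u\otimes u)+\nabla p=\nu\Delta u,\\
\operatorname{div}u=0,\\
u(\cdot,0)=u^0
\end{cases}
\end{equation}
on $\R^2\times\T$, where $\T=\R/\mathbb Z$. There is no force, and $u^0$ does not depend on $\nu$. For $\nu=0$ these are the Euler equations, and we call a weak solution \emph{admissible} if its energy never exceeds the initial energy. Solutions $u^\nu$ of \eqref{NS} \emph{dissipate anomalously} if
\begin{equation}\label{AD}
\limsup_{\nu\to0}\ \nu\int_0^T\!\!\int|\nabla u^\nu|^2\,dx\,dt>0 .
\end{equation}
The theories of turbulence of Kolmogorov and Onsager \cite{On} take such a viscosity-independent loss of energy as their starting point.

On the inviscid side, dissipative solutions are abundant. Sz\'ekelyhidi \cite{Sz} found infinitely many issuing from the flat vortex sheet. For isentropic compressible flow, Chiodaroli--De Lellis--Kreml \cite{CDK} found wild solutions of the Riemann problem. Krupa--Sz\'ekelyhidi \cite{KS} then reached the compressible vortex sheet with a specially chosen pressure, and Horimoto \cite{Ho} treated general pressure laws. It is also proved in \cite{KS} that the sheet is unique among one-dimensional solutions, so that the viscous limit of the unperturbed sheet shows none of this behavior. The authors of \cite{KS} doubt the physical meaning of the wild solutions themselves, and read them as a symptom of instability under multi-dimensional perturbations. Behind this lies a basic question: \emph{can a turbulent loss of energy arise from actual viscous flows?} The incompressible system isolates this question, because it has no shocks. Which Euler solutions are viscous limits is discussed further in \cite{ACM}.

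To our knowledge, no example of \eqref{AD} was known for unforced Leray--Hopf solutions with a fixed datum, or with data converging in $L^2$. Bru\`e--De Lellis \cite{BD} proved \eqref{AD} with a $\nu$-dependent force, and \cite{BCCDS,Ch} strengthened this in the forced setting. Jeong--Yoneda \cite{JY} obtained enhanced dissipation without a force, for data depending on $\nu$. Anomalous dissipation of a passive scalar is known for prescribed velocity fields \cite{DEIJ,AV}, including weak Euler solutions \cite{BSW}, but these fields are not known to be limits of unforced viscous flows. The viscous approximations in \cite{BV} are not Leray--Hopf solutions.

As in \cite{BD,JY}, our flows do not depend on $x_3$. Write $u=(v,\theta)$. Then $v$ solves the planar Navier--Stokes equations, and
\begin{equation}\label{scalar}
\partial_t\theta+v\cdot\nabla\theta=\nu\Delta\theta .
\end{equation}
For divergence-free $v^0\in L^2(\R^2)$ and $\theta^0\in L^\infty(\R^2)$ this system has a unique global solution $u^\nu$, smooth for $t>0$. If also $\theta^0\in L^2$, it is a Leray--Hopf solution of \eqref{NS} and satisfies the energy equality. Our main result is the following.

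\begin{theorem}[Anomalous dissipation without forcing]\label{thm1}
For every $\eta\in(0,1)$ there are a nonzero divergence-free $u^0\in C^\infty\cap L^2(\R^2\times\T)$, independent of $x_3$, and a sequence $\nu_j\to0$ such that
\[
\nu_j\int_0^2\!\!\int_{\R^2\times\T}|\nabla u^{\nu_j}|^2\,dx\,dt\ \ge\ (1-\eta)\,\tfrac12\|u^0\|_{L^2}^2\qquad\text{for all }j .
\]
Moreover, $u^{\nu_j}$ converges weakly to an admissible weak solution $u$ of the Euler equations on $[0,2]$ with datum $u^0$, and $\|u(t)\|^2_{L^2}\le\eta\|u^0\|_{L^2}^2$ for $1<t\le2$.
\end{theorem}

The flat vortex sheet is the datum $v^0=0$, $\theta^0=\operatorname{sgn}x_2$. As in the uniqueness theorem of \cite{KS}, its tangential velocity is a passive quantity. Under perturbations depending only on $x_2$, \eqref{NS} reduces to the heat equation and there is no anomaly (see also \cite{BTW}). One more space variable changes this.

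\begin{theorem}[Small perturbations of a vortex sheet]\label{thm2}
Let $\theta^0=\operatorname{sgn}x_2$, or more generally let $\theta^0\in L^\infty(\R^2)$ be nonconstant. For all $T,\eta>0$ there are a divergence-free $v^0\in C^\infty\cap L^2(\R^2)$ with $\|v^0\|_{L^2}<\eta$, and a disc $B$, such that the solutions with datum $(v^0,\theta^0)$ satisfy
\[
\limsup_{\nu\to0}\ \nu\int_0^T\!\!\int_{B\times\T}|\nabla u^\nu|^2\,dx\,dt>0 .
\]
\end{theorem}

These results have limits. Our $v^0$ is smooth, but it is unbounded and has finer and finer structure towards spatial infinity. The proof uses that the domain is unbounded, and it controls only a sequence of viscosities. We claim no Onsager-critical bounds, and we do not treat the compressible system.

\subsection{Comments on the proofs}

\subsubsection{The mechanism}
A dipole of size $d$ and speed $V$ has energy about $V^2d^2$. As it passes, it shears a strip of fluid of width $d$. This is the drift of Darwin \cite{Da}, whose stirring effect was modeled in \cite{TC}. So about $1/d$ parallel dipoles shear a whole unit disc, at the cost $V^2d$ in energy. We take $V=d^{-9/20}$. Then the cost is summable over a sequence of scales, and the dipoles can start far away and arrive on schedule. They replace the external force.

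Strong shears in alternating directions stretch $\theta$ to scales far below $d$, as in \cite{DEIJ}. There is therefore a viscosity which dissipates $\theta$ and leaves the dipoles of size $d$ intact. Fast dipoles appear in a different role, as building blocks for convex integration, in \cite{BCK,DW}.

\subsubsection{Two difficulties}
A beam of dipoles of constant density would be unstable over a flight of this length. We group the dipoles in swarms with a slight spin, so that each swarm contracts while it approaches and expands afterwards, without collisions.

Next, the large dipoles deflect the small ones by much more than their size, in a way which depends on $\nu$ and which we cannot compute. We show that these deflections range over a set of small metric entropy. A single random arrangement of the small dipoles then works for all of them.

\subsection{Outline}
Section \ref{sec:engine} sets up the dipoles and defines $v^0$. Sections \ref{sec:thm1} and \ref{sec:thm2} prove Theorems \ref{thm1} and \ref{thm2}. Appendix \ref{app:core} controls the vortex cores, and Appendix \ref{app:par} fixes the constants.

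\section{The engine: stirring by dipoles}\label{sec:engine}

We identify $\R^2$ with $\mathbb C$, and $B_R$ is the disc of radius $R$ about $0$. A vortex of strength $\Gamma$ at $z$ has vorticity $2\pi\Gamma\delta_z$ and velocity field $i\Gamma/\overline{(x-z)}$. The \emph{dipole} $(z,p)$ consists of vortices of strengths $\pm\Gamma$ at $z\pm ip/2$. It travels with velocity $\Gamma/\bar p$, and its field is
\begin{equation}\label{dip}
i\nabla\psi=\Gamma\,\overline{\Big(\frac{p}{(x-z)^2+p^2/4}\Big)},\qquad
\psi=\Gamma\log\frac{|x-z-ip/2|}{|x-z+ip/2|}.
\end{equation}

For $\Gamma=p=1$, the position $w$ of a fluid particle relative to the dipole solves
\begin{equation}\label{model}
w'=Q(w)-1,\qquad Q(w)=\overline{(w^2+1/4)^{-1}} .
\end{equation}
This has the first integral $\Phi(w)=\Im w+\log(|w-i/2|/|w+i/2|)$. The set $\{\Phi=0\}$ consists of the real axis and the oval $|w|^2+\frac14=\Im w\coth\Im w$, which encloses both vortices. The only equilibria are the nondegenerate saddles $\pm\sqrt3/2$ on the oval. For $b\neq0$, the orbits with $\Phi=b$ outside the oval satisfy
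\[
w(\tau)+\tau\to c+ib\quad(\tau\to-\infty),\qquad w(\tau)+\tau\to c+\Delta(b)+ib\quad(\tau\to+\infty),
\]
with $c\in\R$. This defines the \emph{drift} $\Delta(b)$. Let $S(\sigma)=\left(\begin{smallmatrix}1&\sigma\\0&1\end{smallmatrix}\right)$.

\begin{lemma}[One dipole]\label{lem:drift}
Along these orbits the linearized flow from $-\infty$ to $+\infty$ is $S(\Delta'(b))$, and $\Delta'\not\equiv0$. For $m=0,1,2$,
\begin{align*}
\textstyle\int|\nabla^mQ|\,d\tau&\le C\log(2/|b|), & |\Delta'|+|\Delta''|&\le C|b|^{-C} &&\text{if }|b|\le1,\\
\textstyle\int|\nabla^mQ|\,d\tau&\le C|b|^{-1-m}, & |\Delta'|+|\Delta''|&\le C|b|^{-2} &&\text{if }|b|\ge1 .
\end{align*}
\end{lemma}

\begin{proof}
Outside the oval $|\nabla^mQ|\le C|w|^{-2-m}$. For $|b|\le1$ the orbit spends a time comparable to $\log(2/|b|)$ in $B_4$. This gives the integral bounds. The linearized flow is the derivative of $c+ib\mapsto c+\Delta(b)+ib$, and Gronwall's inequality for the first two variations bounds $\Delta'$ and $\Delta''$. Finally $\Delta=\int\Re Q\,d\tau$ and $Q=1$ at the saddles, so $\Delta(b)\to\infty$ as $b\to0$.
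\end{proof}

To a small length $d$ we attach the parameters
\begin{gather*}
J=d^{-\kappa},\quad L=J^{A_1},\quad\beta=J^{-A_2},\quad V=d^{-9/20},\quad\Gamma=Vd,\quad\ell=\beta d^{11/40},\\
\Lambda=\lceil\sqrt V\rceil,\quad\Omega=\frac{\beta}{100\Lambda},\quad M=\Big\lceil\frac{J\ell^2}{d}\Big\rceil,\quad H=\frac{d^2}{\ell^3},\quad a=d^{A_3},\quad r=a^{1/5}.
\end{gather*}
Here $A_1\ll A_2$ and $A_3$ are large absolute constants, and $\kappa$ is small. We write $f\lesssim g$ for $f\le Cg$ with $C$ absolute. We write $f\la g$ for $f\le J^Cg$ with $C$ depending only on $A_1,A_2$. Since $\kappa$ is chosen afterwards, these factors $J^C$ are at most $d^{-1/1000}$. Appendix \ref{app:par} lists the powers of $d$ which occur.

\begin{definition}[Block]\label{def:block}
A \emph{block} with scale $d$, time $t_*\in(\frac12,1)$ and direction $1$ consists of $M$ \emph{swarms}, indexed by $\mu=1,\dots,M$. Each swarm has one dipole for each pair of integers with $|\ell m_1|\le3$ and $|\ell(3m_2+m_1)|\le3$. The \emph{label} of that dipole is
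\[
\zeta=\ell\big(m_1+i(3m_2+m_1+2\vartheta)\big),
\]
where the \emph{jitter} $\vartheta\in[0,1]$ is chosen separately for every dipole of the block. Its \emph{straight path} is
\[
z^0=(1+i\alpha_\mu)s+(1+i\Omega s)\zeta,\qquad s=V(t-t_*)-100\mu,\qquad\alpha_\mu=\beta\,\frac{\mu\bmod\Lambda}{\Lambda}.
\]
Blocks with other directions are obtained by rotation about $0$.
\end{definition}

A block has $N\asymp J/d$ dipoles. It crosses $B_4$ during the interval $I=[t_*,t_*+100(M+1)/V]$, whose length is $|I|\lesssim J\beta^2$. For each dipole put $s_\pm=\max(\pm s,0)$, $D=1+\Omega|s|$ and $c=dz^0/ds=1+O(\beta)$. We describe $p$ by the complex number $q$ defined by $\Gamma/\bar p=Vce^q$.

\begin{lemma}[Spacing]\label{lem:space}
Let $0\le t\le2$, and evaluate $D$ at the dipole $j$. If $l$ is in the same swarm, then $|z_j^0-z_l^0|\ge\frac12D|\zeta_j-\zeta_l|\ge\frac12\ell D$. If $j,l$ are in swarms $\mu\ne\mu'$, then $|z_j^0-z_l^0|\ge D+|\mu-\mu'|$. Consequently
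\begin{equation}\label{sums}
\sum_{l\ne j}|z_j^0-z_l^0|^{-2}\la\ell^{-2}D^{-1},\qquad\sum_{l\ne j}|z_j^0-z_l^0|^{-3}\lesssim(\ell D)^{-3}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim is immediate. For $\mu\neq\mu'$, either $|\alpha_\mu-\alpha_{\mu'}|\ge100\Omega$ or $|\mu-\mu'|\ge\Lambda\ge\Omega|s|$. In both cases the centers of the swarms are at least $40(|\mu-\mu'|+\Omega|s|)$ apart, while their radii add up to at most $10D+|\mu-\mu'|$. The sums follow, since a swarm has $O(\ell^{-2})$ members and $\ell D\le1$.
\end{proof}

\begin{definition}[Backgrounds and rays]
Let $m_0=\lceil4/\kappa\rceil+2$. A \emph{background} is a vector field $U$ on $B_{4V}\times[0,2]$ with
\[
(1+|z|)^{2+m}\big(|\nabla^mU|+|\partial_t\nabla^mU|\big)\le J\qquad(0\le m\le m_0).
\]
The \emph{ray} $(z^U,q^U)$ of a dipole is the solution of
\[
\dot z=\Gamma/\bar p+U(z,t),\qquad i\dot p=\nabla U(z,t)[ip],\qquad (z,q)|_{t=0}=(z^0(0),0).
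\]
\end{definition}

With $'=d/ds$ the ray equations read $z'=ce^q+U/V$ and $q'=O(|\nabla U|/V)$. Along the ray $1+|z|\gtrsim1+|s|$. Integrating these equations and their $\zeta$-derivatives gives
\begin{equation}\label{ray}
|q^U|\la V^{-1}(1+s_-)^{-2},\qquad|z^U-z^0|+|\nabla_\zeta(z^U-z^0)|\la V^{-1}(1+s_+).
\end{equation}

Fix a $(d/\beta)$-net $\mathcal N$ of the set of backgrounds for the norm $\max_{m\le2}\sup(1+|z|)^{2+m}|\nabla^mU|$. On a disc or an annulus, the unit ball of $C^{m_0}$ has an $\epsilon$-net in $C^2$ with at most $\exp(C_{m_0}\epsilon^{-2/(m_0-2)})$ elements \cite{KT}. Apply this on $O(\log V)$ rescaled dyadic regions, at $O(J\beta/d)$ equally spaced times. We see that $\mathcal N$ can be chosen with
\begin{equation}\label{entropy}
\log\#\mathcal N\le J^3\beta/d .
\end{equation}

Given $U$ and $x\in B_2$, let $x(t)$ be the integral curve of $U$ with $x(t_*)=x$. Let $t_j\in I$ be the time at which $x(t)-z_j^U(t)$ is purely imaginary. The \emph{impact parameter} $b_j$ is defined by $x(t_j)-z_j^U(t_j)=i\,d\,b_j$. We call $x$ \emph{good for $U$} if
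\begin{equation}\label{good}
\min_j|b_j|\ge J^{-2},\qquad\#\{j:|b_j|\le R\}\le J^2R\ \ \text{for all }R\ge1,\qquad\Big|\sum_j\Delta'(b_j)\Big|\ge J^{1/4}.
\end{equation}

\begin{lemma}[Choice of the jitters]\label{lem:jitter}
The jitters can be chosen so that, for every $U\in\mathcal N$, the points of $B_2$ which are not good for $U$ have area at most $J^{-1/5}$.
\end{lemma}

\begin{proof}
Fix $U$. By \eqref{ray} and $J|I|\ll1$, in each swarm $d\,b_j$ is a function of $(x,\zeta)$ which is $C^1$-close to $\Im(x-\zeta)$. So $\{x:|b_j|\le R\}$ has area $O(Rd)$. Use Markov's inequality for $R=J^{-2}$ and for dyadic $1\le R\lesssim1/d$. Whatever the jitters, the first two conditions in \eqref{good} fail on an area $O(J^{-1}\log\frac1d)$. Where they hold, the terms with $|b_j|>J^2$ contribute $O(1)$ to the sum in \eqref{good}.

Now take the jitters independent and uniform, and put $\xi_j=\Delta'(b_j)\mathbf 1_{|b_j|\le J^2}$. For fixed $x$ the $\xi_j$ are independent. Among any three consecutive values of $m_1$ in a swarm, there is a dipole for which $b_j$ vanishes at some $\vartheta\in[\frac18,\frac78]$. There are $\gtrsim M/\ell$ such dipoles. Since $\Delta'\not\equiv0$, there is an absolute $\lambda>0$ such that each of them has $\mathbb P(|\xi_j|>\lambda)\gtrsim d/\ell$ and $\mathbb P(\xi_j=0)\ge\frac12$.

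Let $\mathcal Q(\xi,\lambda)=\sup_y\mathbb P(y\le\xi\le y+\lambda)$. The Kolmogorov--Rogozin inequality \cite{Ro} states that, for $\lambda'\ge\lambda$,
\[
\mathcal Q\Big(\sum\xi_j,\lambda'\Big)\le C\frac{\lambda'}{\lambda}\Big(\sum\big(1-\mathcal Q(\xi_j,\lambda)\big)\Big)^{-1/2}.
\]
The last sum is $\gtrsim Md/\ell^2\ge J$. Hence the area $F_U$ of $\{x\in B_2:|\sum\xi_j|\le2J^{1/4}\}$ has mean $O(J^{-1/4})$.

Changing one jitter changes $F_U$ by at most $\gamma=CJ^2d$. McDiarmid's inequality \cite{Mc} gives
\[
\mathbb P\big(F_U\ge\E F_U+J^{-1/4}\big)\le\exp\big(-2J^{-1/2}/(N\gamma^2)\big)\le\exp(-J^{-6}/d).
\]
By \eqref{entropy}, with $A_2\ge10$, a union bound over $\mathcal N$ finishes the proof.
\end{proof}

We now define $v^0$. Let $d_{k+1}=d_k^P$. \emph{Stage} $k$ consists of $n$ blocks of scale $d_k$, with the jitters of Lemma \ref{lem:jitter}. A subscript $k$ refers to the parameters of this stage. The times $t_*$ increase from block to block and from stage to stage. We choose the times and directions so that:
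\begin{enumerate}[(a)]
\item consecutive directions are orthogonal to within $1/100$;
\item for any two blocks, the times differ by at least $1/J$ and the axes make an angle at least $1/J$, where $J$ belongs to the earlier block.
\end{enumerate}
This is possible because $J_k\ge n2^{k+20}$ when $d_1$ is small.

By \eqref{dip}, the other dipoles of a block add to $q_j'$, at leading order, the term
\[
\mathcal B_j=-\frac{2\Gamma}{V}\frac{p_j}{\bar p_j}\sum_{l\ne j}\frac{p_l}{(z_j-z_l)^3}.
\]
Let $\mathcal B^0_j$ be its value on the straight paths with $q=0$. By \eqref{sums}, $|\mathcal B_j^0|\lesssim HD^{-3}$. To compensate for it, put $q_j^1=\int_0^s\mathcal B_j^0$ and $z_j^1=c_j\int_0^sq_j^1$. Then
\begin{equation}\label{first}
|q^1|\la H\min(|s|,\Lambda),\qquad|z^1|\la H|s|\min(|s|,\Lambda).
\end{equation}

At $t=0$, place each dipole at $z=z^0+z^1$, with $q=q^1$. Replace each of its two Dirac masses by a \emph{core}: the uniform probability density on a disc of radius $a$, mollified at scale $a^{100}$. Let $v_k^0$ be the velocity field of stage $k$, and put $v^0=\sum_kv_k^0$.

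One dipole has energy $O(\Gamma^2\log\frac da)$, and two dipoles at distance $R\gg d$ have interaction energy $O(\Gamma^2d^2/R^2)$. By \eqref{sums} a block has energy $\la N\Gamma^2\la d^{1/10}$. Therefore
\begin{equation}\label{energy}
\|v_k^0\|_{L^2}\le d_k^{1/30}.
\end{equation}
So $v^0\in L^2$. It is smooth, since stage $k$ starts at distance $\gtrsim V_k$ from the origin.

\section{Proof of Theorem \ref{thm1}}\label{sec:thm1}

We begin with the key proposition. It says that two Brownian particles, traced backwards from the same point, separate by a distance which does not shrink with the viscosity. Put
\[
\nu_K=a_K^{200},\qquad T_K=1+\nu_Ka_K^4 .
\]

\begin{proposition}[Separation]\label{prop:key}
Given $\eta\in(0,1)$, choose $d_1$ small enough. Then there is $\delta>0$ such that the following holds for all large $K$ and all $K'\ge K$. Let $v$ solve the planar Navier--Stokes equations with $\nu=\nu_K$ and datum $\sum_{k\le K'}v_k^0$. Let $x$ be uniformly distributed in $Q_0=[-\frac12,\frac12]^2$, and let $X,X'$ solve
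\[
X_t=x-\int_t^{T_K}v(X_\tau,\tau)\,d\tau-\sqrt{2\nu}\,(W_{T_K}-W_t)
\]
with independent Brownian motions. Then the event
\[
\mathcal A=\Big\{\sup_t|X_t-x|\le\eta,\quad\sup_t|X'_t-x|\le\eta,\quad|X_0-X_0'|\ge\delta\Big\}
\]
has probability at least $1-\eta$.
\end{proposition}

The proof is in Section \ref{sec:key}. We first deduce Theorem \ref{thm1}.

\step1 We use a local form of the fluctuation--dissipation relation of \cite{DE}. By \eqref{scalar}, $\theta(X_t,t)$ is a bounded martingale in reversed time. Stop it when $X$ leaves $B_2$. The law of $X_t$ has density at most $1$. So the expected quadratic variation is at most $2\mathcal D_K$, where
\[
\mathcal D_K=\nu_K\int_0^{T_K}\!\!\int_{B_2}|\nabla\theta|^2 .
\]
The expected quadratic variation also equals half the mean square difference of the stopped values for $X$ and $X'$. Neither particle is stopped on $\mathcal A$. Hence
\begin{equation}\label{FD}
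\min\big(\mathcal D_K,\|\theta^0\|_\infty^2\big)\ge\tfrac14\E\big[\,|\theta^0(X_0)-\theta^0(X'_0)|^2\,\mathbf 1_{\mathcal A}\big].
\end{equation}

At fixed $\nu$, the energy estimates show that $v\in C_tL^2$, and then $\nabla\theta\in L^2(B_2\times(0,2))$, depend continuously on the planar datum in $L^2$. So any lower bound for an average of the left side of \eqref{F​D} over a bounded family of $\theta^0$, uniform in $K'$, also holds for the full datum $v^0$.

\step2 Let $\chi\in C_c^\infty$ satisfy $0\le\chi\le1$, equal $1$ within distance $\eta$ of $Q_0$, and have $\int\chi^2\le1+C\eta$. Take $\theta^0=\chi\cos(R\,e\cdot x+\varphi)$, and average over unit vectors $e$ and phases $\varphi$. On $\mathcal A$, the average of $|\theta^0(X_0)-\theta^0(X_0')|^2$ is that of $1-\cos(R\,e\cdot(X_0-X_0'))$. This is at least $1-\eta$ once $R\delta$ is large.

By Step 1 and the reverse Fatou lemma, some choice of $(e,\varphi)$ gives
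\[
\limsup_K\mathcal D_K\ge\tfrac14(1-\eta)^2,\qquad\text{while}\qquad\tfrac12\|\theta^0\|_{L^2}^2\le\tfrac14(1+C\eta).
\]
Multiply $\theta^0$ by a constant so large that the energy of $v^0$ is negligible, and rename $\eta$. This proves the first assertion, with the dissipation taking place before time $T_K$.

\step3 We show in \eqref{approx} and \eqref{uniform} below that, for $t\ge\nu_K$ and up to a uniformly vanishing error, $v$ is a sum of fields $\tilde v_k$. Each has $\|\tilde v_k\|_{L^2}\le d_k^{1/30}$, and vorticity bounded in $L^1\cap L^\infty$ independently of $K,K'$. This gives a uniform spatial modulus of continuity in $L^2_{\rm loc}$. The equation bounds $\partial_tv$ in a negative Sobolev space, so a subsequence of $v^{\nu_K}$ converges strongly in $L^2_{\rm loc}(\R^2\times[0,2])$.

We may also assume that $u^{\nu_K}(t)$ converges weakly in $L^2$, uniformly in $t$. The only nonlinear terms are $v\otimes v$ and $v\theta$, so the limit is a weak Euler solution with datum $u^0$. Its energy bounds follow from the energy equality, lower semicontinuity and $T_K\to1$. \qed

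\subsection{Proof of Proposition \ref{prop:key}}\label{sec:key}

Throughout, $\nu=\nu_K$.

\step1 \emph{Viscosity removes the stages beyond $K$.} The vorticity solves the linear equation \eqref{scalar}. Split it as $\omega^K+\varpi$, where $\omega^K$ is the solution starting from the stages $k\le K$, and split $v=v^K+w$ accordingly. The $L^1$ and $L^\infty$ norms of $\omega^K$ do not increase, so $\|v^K\|_\infty\le a_K^{-2}$.

Let $\epsilon=\|w(0)\|_2\le2d_{K+1}^{1/30}$. From $\partial_tw+\varpi v^\perp+\nabla\pi=\nu\Delta w$ we get
\begin{equation}\label{w}
\tfrac12\tfrac{d}{dt}\|w\|_2^2+\nu\|\varpi\|_2^2\le a_K^{-2}\|\varpi\|_2\|w\|_2 .
\end{equation}
With $\tau=\nu a_K^4$, Gronwall's inequality gives $\nu\int_0^\tau\|\varpi\|_2^2\lesssim\epsilon^2$. Since $\|\varpi\|_2$ is nonincreasing, $\|\varpi(t)\|_2^2\lesssim\epsilon^2/(\nu\min(t,\tau))$ for all $t$. Inserting this in \eqref{w} gives $\|w\|_2\lesssim\epsilon\nu^{-2}$ on $[0,2]$.

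For every divergence-free drift, solutions of \eqref{scalar} obey Nash's estimate \cite{Na}
\begin{equation}\label{nash}
\|f(t+\tau)\|_\infty\lesssim(\nu\tau)^{-1/m}\|f(t)\|_{L^m},\qquad m=1,2,\quad\tau>0.
\end{equation}
Thus $\|w\|_\infty\lesssim\|w\|_2^{1/2}\|\varpi\|_\infty^{1/2}\le\epsilon\nu^{-C}t^{-1/2}$. Taking $P$ large, we obtain
\begin{equation}\label{wsmall}
\|w(t)\|_\infty\le\nu^{A}\,t^{-1/2}\qquad(0<t\le2),
\end{equation}
with $A$ as large an absolute constant as we wish.

Next we remove the diffusion from the remaining stages. Call a Brownian path \emph{tame} if $\sup_{t\le2}|\sqrt{2\nu}\,W_t|\le\nu^{1/3}$. The other paths have probability $O(\exp(-c\nu^{-1/3}))$. Consider the area-preserving flow of
\begin{equation}\label{Y}
\dot Y=v(Y+\sqrt{2\nu}\,W_t,\,t).
\end{equation}
If $Y_0$ is distributed as an initial core, then the law of $Y_t+\sqrt{2\nu}W_t$ is the evolution of that core under \eqref{scalar}. From now on, the \emph{core} at time $t$ means the law of $Y_t$ conditioned on tameness. Its density is at most $1/(\pi a_k^2)$.

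Let $\tilde v_k$ be the field induced by the cores of stage $k$. Then for $\nu\le t\le2$ and tame paths,
\begin{equation}\label{approx}
v=\sum_{k\le K}\tilde v_k+O(a_K^{25}),\qquad\dot Y=\sum_{k\le K}\tilde v_k(Y,t)+O(a_K^{25}).
\end{equation}
This follows from \eqref{wsmall}, the density bounds, and the inequality
\[
|y^{-1}-y'^{-1}|\lesssim|y-y'|^{1/2}\big(|y|^{-3/2}+|y'|^{-3/2}\big).
\]
During $[0,\nu]$ every particle moves by at most $\nu^{1/3}$.

\step2 \emph{The dipoles follow their rays.} Define $z_j,p_j,q_j$ from the centers of mass of the two cores of each dipole.

\begin{lemma}\label{lem:flight}
On $[\nu,2]$, each core of a stage $k\le K$ is supported within $r_k$ of its center. For each block of these stages there is $U\in\mathcal N$ such that $\hat z=z-z^U-z^1$ and $\hat q=q-q^U-q^1$ satisfy
\begin{equation}\label{flight}
|\hat z_j|\le d^{9/8}(1+s_+),\qquad|\hat q_j|\le d^{9/8}.
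\end{equation}
During $I$, the field of the earlier stages is within $d/\beta$ of $U$ in $C^2(B_4)$.
\end{lemma}

\begin{proof}
Let $[\nu,\bar t\,]$ be the maximal interval on which the support property holds and, in every block,
\begin{equation}\label{boot}
|q_j|\le\beta,\quad|z_j-z_j^0|\le\beta(1+|s|),\quad|(z_j-z_l)-(z_j^0-z_l^0)|\le\tfrac12|z_j^0-z_l^0| .
\end{equation}
We will improve all of these bounds on that interval.

Take two blocks, and let $V,J$ belong to the earlier one. By (b), at each time one of them is at distance $\gtrsim V/J$ from the origin, and their axes diverge. So they are at least $V/J^3$ apart. A dipole has field $O(\Gamma d/R^2)$ at distance $R\gg d$. Hence all the stages after $k$ induce a velocity at most $d_{k+1}^{1/2}\le a_k^{25}$ on the cores of stage $k$.

By \eqref{approx}, Lemma \ref{lem:core} now applies to each stage. It improves the support bound. It also shows that the centers move as point vortices in the field of the earlier stages, up to $O(d^{20})$.

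Fix a block of stage $k$. Compute the field of the earlier stages with a smooth kernel which equals the Biot--Savart kernel outside $B_1$. Extend it to be constant in time outside $[\nu,\bar t\,]$. The earlier vorticity has integral zero and lies in $B_{4V_{k-1}}$, and its particles have speed $O(a_{k-1}^{-2})$. So for large $P$ this field is a background. Let $U\in\mathcal N$ be nearest to it. This gives the last assertion of the lemma.

We prove \eqref{flight} by a second continuity argument. At $t=\nu$ both errors are $O(d^{20})$. Assume \eqref{flight}. Then the relative change of any $z_j-z_l$ or $p_l$ from its straight value is
\begin{equation}\label{rel}
\la V^{-1}\big(1+\min(s_+,\Lambda)\big),
\end{equation}
with $s$ evaluated at $j$. Indeed, within a swarm the rays contribute $\la(1+s_+)/(VD)$ by the derivative bound in \eqref{ray}, while $z^1$ and $\hat z$ contribute $\la(H\Lambda^2+d^{9/8}\Lambda)/\ell\la V^{-1}$. For different swarms, divide the bounds \eqref{ray}, \eqref{first} and \eqref{flight} by $D+|\mu-\mu'|$. Finally $|q_l|\la V^{-1}$.

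Subtracting the equations gives $\hat z'=c\hat q+E$ and $\hat q'=F$. By \eqref{sums} and \eqref{rel},
\begin{align*}
|F|&\la\frac{H}{D^3}\,\frac{1+\min(s_+,\Lambda)}{V}+\frac{d}{V(1+|s|)^2},\\
|E|&\la(|q^U|+|q^1|+|\hat q|)(|q^1|+|\hat q|)+\frac{d^2}{\ell^2D}+\frac{d}{V(1+|s|)} .
\end{align*}
The first term of $F$ bounds $\mathcal B-\mathcal B^0$, including the correction for the finite size of the dipoles. The first term of $E$ comes from expanding $e^q$. The second is the velocity induced by the rest of the block. The last term in each line collects the error of the net, the variation of the background over the displacements $z^1+\hat z$, $q^1+\hat q$ and $\pm ip/2$, the other blocks of the stage, and the core error.

Integrating over $|s|\le2V$, with \eqref{ray} and \eqref{first}, we find
\[
\int(1+s_-)|F|\,ds\la\frac{H\Lambda^2}{V}+\frac dV\la H,\qquad\int^s|E|\la H(1+s_+).
\]
Since $s-s'\le(1+s_+)(1+s'_-)$, it follows that $|\hat q|\la H$ and $|\hat z|\la H(1+s_+)$. As $H\la d^{47/40}$, this improves \eqref{flight}. Then \eqref{ray}, \eqref{first} and \eqref{rel} improve \eqref{boot}. So $\bar t=2$.
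\end{proof}

The computation which gave \eqref{energy} now applies at every time, and yields
\begin{equation}\label{uniform}
\|\tilde v_k(t)\|_{L^2}\le d_k^{1/30}.
\end{equation}

We will need the velocity in $C^2$ away from the cores. For $t\ge\frac14$ we have $\|v\|_{C^3}\le\nu^{-C}$ by parabolic regularity. The field $w$ and the field of the paths which are not tame are $O(\nu^A)$ in $L^\infty$. By interpolation, their sum is $O(\nu)$ in $C^2$ at points which are at least $d_k/100$ away from the centers of stage $k$, for every $k\le K$. In particular, for $t\ge\frac14$ outside the crossing intervals,
\begin{equation}\label{gap}
\|v(t)\|_{C^2(B_4)}\le d_1^{1/3}.
\end{equation}
During the crossing interval $I$ of a block, at such points of $B_4$,
\begin{equation}\label{field}
v=U+\sum_ji\nabla\psi_j+O(d/\beta)\quad\text{in }C^2,
\end{equation}
where $\psi_j$ is given by \eqref{dip} for the dipole $(z_j,p_j)$ of that block.

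\step3 \emph{A block acts as a strong shear.}

\begin{lemma}\label{lem:shear}
Fix a tame path and a block of a stage $k\le K$, rotated to have direction $1$. Let $\Xi$ be the flow map of \eqref{Y} over $I$. Let $x$ be good for $U$, and let $|y-x|\le d^{3/2}$. Then the trajectory of $y$ stays within $1/J$ of $x$, and
\[
\Big|\nabla\Xi(y)-S\Big(\sum_j\Delta'(b_j)\Big)\Big|\le J^{-1},\qquad|\nabla\Xi(y)|\la1,\qquad|\nabla^2\Xi(y)|\la d^{-1}.
\]
\end{lemma}

\begin{proof}
In this proof the exponents $C$ do not depend on $A_1,A_2$. The Brownian shift in \eqref{Y} is absorbed in the error of \eqref{field}.

Call $j$ \emph{near} if $|b_j|\le L$, and then call $|t-t_j|\le Ld/V$ its \emph{encounter}. There are at most $J^2L$ encounters. They are disjoint, because the dipoles are $\gtrsim\ell$ apart. By Lemma \ref{lem:flight}, during an encounter
\begin{equation}\label{enc}
(x(t)-z_j(t))/d=-V(t-t_j)/d+ib_j+O(\beta L).
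\end{equation}

We argue by continuity. Assume that $|Y-x(t)|\le J^3d$, that $\int\sum_j|\nabla\psi_j|\,dt\le J^3d$ along $Y$, and that $Y$ stays $d/100$ away from the vortex centers. Outside its own encounter, if it has one, a dipole satisfies $|Y-z_j|\gtrsim d|b_j|+V|t-t_j|$. Write $\int^*$ for the integral over those times. By \eqref{good},
\begin{equation}\label{far}
\sum_j\int^*|\nabla\psi_j|\lesssim dJ^2\log\tfrac1d,\qquad\sum_j\int^*\big(|\nabla^2\psi_j|+d|\nabla^3\psi_j|\big)\lesssim J^2/L .
\end{equation}

To locate $Y$ in the transverse direction, consider
\[
h=\Im(Y-x(t))+V^{-1}\sum_j\psi_j(Y,t).
\]
We have $\dot z_j=V(1+O(\beta))$ and $|\dot p_j|\lesssim Jd$. The field $\sum i\nabla\psi_j$ is orthogonal to $\sum\nabla\psi_j$, and its imaginary part cancels the leading part of $V^{-1}\sum\partial_t\psi_j$. Therefore
\[
|\dot h|\lesssim\beta\sum_j|\nabla\psi_j|+J^4d+d/\beta .
\]
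Dipoles at distance $\gtrsim\ell$ contribute $\la d^2/\ell^2\ll\beta d$ to $h$. It follows that $|h|\lesssim\beta J^3d$ throughout. So in an encounter, \eqref{enc} shows that $w=(Y-z_j)/d$ satisfies $\Phi(w)=b_j+O(\beta L)$, and it starts with $\Re w=L+O(J^3)$.

In the time variable $Vt/d$, this $w$ solves \eqref{model} up to an error $O(\beta)$ in $C^2$, for a duration $2L$. By Lemma \ref{lem:drift} and $|b_j|\ge J^{-2}$, the Gronwall factor is at most $J^C$. Hence $w$ stays within $\beta(JL)^C$ of an outer orbit with parameter $b_j$. The derivative of the flow over the encounter is
\[
S(\Delta'(b_j))+O\big(J^CL^{-2}+\beta(JL)^C\big),
\]
where the first error accounts for the two omitted ends of the orbit. Together with \eqref{far}, \eqref{good} and Lemma \ref{lem:drift}, this improves the continuity hypotheses.

The shears commute, and $\sum_j|\Delta'(b_j)|\le J^C$. So all partial products of the shears, and their inverses, are bounded by $J^C$. Multiplying the pieces and using \eqref{far}, we obtain
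\[
\nabla\Xi=S\Big(\sum_j\Delta'(b_j)\Big)+O\big(J^C/L+\beta(JL)^C\big).
\]
The error is at most $1/J$ if $A_1$, and then $A_2$, are large. The same argument bounds the derivative and its inverse by $J^C$ at all intermediate times. Since $\int|\nabla^2v|\,dt\le J^C/d$ along $Y$, variation of constants gives the bound on $\nabla^2\Xi$.
\end{proof}

\step4 \emph{Stretching.} Fix a tame path. Let $\Psi$ be the backward flow of \eqref{Y} from time $1$ to the start of the first block. Write $\Psi=\Psi_m\circ\dots\circ\Psi_1$, where $m=nK$ and each $\Psi_i$ runs backwards through a gap and then through one block. The symbols $d,J$ attached to $\Psi_i$ are those of its block.

Call $z\in B_1$ \emph{regular} if its backward trajectory is at a good point at the start of every block, and let $G$ be the set of regular points. The flows preserve area. By Lemmas \ref{lem:jitter} and \ref{lem:shear}, the image of the good set of a block covers $B_2$ up to an area $O(J^{-1/5})$. As long as a trajectory has been good, it has moved by at most $d_1^{1/3}+n\sum_kJ_k^{-1}\ll\eta$. Hence
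\begin{equation}\label{G}
|B_1\setminus G|\lesssim n\sum_kJ_k^{-1/5}\ll\eta .
\end{equation}

Let $z\in G$. On the disc of radius $d^{5/3}$ around the corresponding point of the orbit of $z$, Lemma \ref{lem:shear} and \eqref{gap} give $|\nabla\Psi_i|\la1$ and $|\nabla^2\Psi_i|\la1/d$. There, a vector making an angle at least $\pi/3$ with the axis of the block is stretched by a factor at least $J^{1/5}$, and turned to within $\pi/20$ of that axis. By (a) it is then stretched by $\Psi_{i+1}$ as well.

Foliate the plane by lines orthogonal to the axis of the last block of stage $K$. On the line through $z$, extend an interval $I_z$ to each side of $z$ as far as possible under the following constraints: that half has length at most $d_K^2$, and for each $i$ its image under $\Psi_i\circ\dots\circ\Psi_1$ has length at most $d^2$. All these curves lie in the discs just described.

Stage $k$ multiplies lengths by at least $J_k^{n/5}\ge d_{k+1}^{-2}$. So the constraint which stops the extension is the last one. Consequently
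\[
\operatorname{length}\Psi(I_z)=2d_1^2,\qquad|I_z|\le d_{K+1}^2 .
\]

Let $\phi_i$ be the oscillation of the tangent direction along the $i$th image of $I_z$. A matrix of determinant one contracts angles by the square of its stretching factor. So $\phi_i\le\frac12\phi_{i-1}+J^Cd$, and by induction $\phi_i\le d^{1/2}$. The logarithm of the stretching factor of $\Psi_i$ therefore oscillates by at most $J^C(\phi_{i-1}+d)\le d^{1/3}$ along the curve. These bounds sum to less than $1$, and $\Psi(I_z)$ is nearly straight.

So for any disc $\mathcal O$ of radius $\delta'$, the proportion of $I_z$ mapped into $\mathcal O$ is $O(\delta'/d_1^2)$. On each line, select a cover by the intervals $I_z$ with overlap at most two, and apply Fubini's theorem. For every disc $\mathcal O'$ of radius at least $d_{K+1}^2$ we get
\begin{equation}\label{anti}
|G\cap\mathcal O'\cap\Psi^{-1}(\mathcal O)|\lesssim\frac{\delta'}{d_1^2}\,|\mathcal O'| .
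\end{equation}

\step5 \emph{Conclusion.} Put $\sigma=\sqrt{\nu(T_K-1)}=\nu a_K^2\ge d_{K+1}^2$. On $[1,T_K]$ the drift moves a particle by $O(\sigma)$. So for some $R=R(\eta)$, the particle $X$ stays within $R\sigma$ of $x$ during this interval with probability at least $1-\eta/10$.

Given $x$, the law of $X_1$ has density $O(\sigma^{-2})$ by \eqref{nash}. Unconditionally its density is at most $1$. Also $X_1$ is independent of $W|_{[0,1]}$, which determines $\Psi$ and $G$, and $Y=X-\sqrt{2\nu}W$ solves \eqref{Y}. By \eqref{G}, with probability at least $1-\eta/5$ the path is tame, the bound $R\sigma$ holds and $Y_1\in G$. In that case $\sup_t|X_t-x|\le\eta$. The same is true for $X'$.

Condition on $x$, on $X'$ and on $W|_{[0,1]}$, and apply \eqref{anti}. The probability that these events hold, and that the two particles are within $\delta'/2$ of each other at the start of the first block, is $O(R^2\delta'/d_1^2)$. Choose $\delta'$, independent of $K$ and $K'$, so that this is at most $\eta/5$.

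Before the first block, \eqref{approx} and \eqref{wsmall} show that on $B_4$ the field $v$ is $1$-Lipschitz, up to an error which tends to $0$ in $L^1_tL^\infty_x$ as $K\to\infty$. So $|X_0-X_0'|\ge\delta:=\delta'/10$ for large $K$. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}

\step1 Take $v^0$ and $\delta$ from Proposition \ref{prop:key}, with $\frac12$ in place of $\eta$. For $\lambda>0$, the transformation
\[
v\mapsto\frac{2\lambda}{T}\,v\Big(\frac x\lambda,\frac{2t}T\Big),\qquad\theta\mapsto\theta\Big(\frac x\lambda,\frac{2t}T\Big),\qquad\nu\mapsto\frac{2\lambda^2}{T}\,\nu
\]
maps solutions to solutions. It multiplies $\|v^0\|_{L^2}$ by $2\lambda^2/T$, which is as small as we wish. Since $\theta^0(\lambda\,\cdot)$ is again bounded and nonconstant, it suffices to treat $T=2$ with a rigid motion of $v^0$ as the planar datum. Equivalently, we may keep $v^0$ and replace $\theta^0$ by $\theta^0\circ g$, where $g(x)=ex+h$ and $|e|=1$.

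\step2 Define
\[
m_R(\varrho)=\int_{|e|=1}\int_{|h|<R}|\theta^0(h+\varrho e)-\theta^0(h)|^2\,dh\,de .
\]
This is continuous in $\varrho$ and increasing in $R$. Translations of a fixed length $\varrho>0$ generate all translations, so $m_R(\varrho)>0$ for large $R$. By compactness, there are $R$ and $c>0$ with $m_R\ge c$ on $[\delta,4]$.

Apply \eqref{FD} to $\theta^0\circ g$, and integrate over $|e|=1$ and $|h|<R+2$. The right side has integral at least $\frac c4\mathbb P(\mathcal A)\ge\frac c8$. As explained after \eqref{FD}, this lower bound passes to the full datum $v^0$. By the reverse Fatou lemma, $\limsup_K\mathcal D_K>0$ for some $g$. \qed

\appendix

\section{A quantitative confinement lemma}\label{app:core}

The classical localization estimates \cite{MP} allow only times of order $\log(1/a)$, which is not enough here. Meyer \cite{Me} used the energy to confine nearly circular vortices for a negative power of $a$. We need a version which tolerates errors and has polynomial constants. The proof combines an energy argument in the spirit of \cite{Me} with the moment method of \cite{ISG}.

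\begin{lemma}\label{lem:core}
Consider one stage on an interval $[\nu,\bar t\,]\subset[\nu,2]$. Suppose that its cores are supported within $r$ of their centers, and that the centers are at least $d/2$ apart. Suppose that its particles move, up to $O(a^{25})$, with the field of this stage and the earlier ones. Suppose that the earlier cores are at distance at least $1$, with total absolute strength and particle speeds at most $1/d$.

Then the cores are supported within $3r/4$ of their centers. Each center moves, up to $O(d^{20})$, with the field of the earlier stages plus that of point vortices at the other centers.
\end{lemma}

\begin{proof}
Write $O_*(f)$ for a quantity bounded by $d^{-C}f$, where $C$ does not depend on $A_3$. Let $\mathcal I$ be the largest second moment of a core about its center, over the stage and the interval.

Fix a core, of strength $\gamma=\pm\Gamma$. Let $\xi$ be the position of a particle relative to the center, and let $\rho$ be its law. Put $\mathcal K(\xi)=i/\bar\xi$. Replacing the other cores of the stage by point vortices changes their field on this core by $O_*(\mathcal I)$ in $C^1$. The self-induced velocity has mean zero. So the center moves as claimed with error $O_*(\mathcal I+a^{25})$, and
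\begin{equation}\label{xi}
\dot\xi=\gamma\,\mathcal K*\rho(\xi)+i\nabla\Re g(\xi,t)+E_1(\xi,t)+O(a^{25}).
\end{equation}
Here $E_1=O_*(\mathcal I)$ in $C^1$. The function $g$ is holomorphic in $|\xi|<d/4$, with $|g|+|\partial_tg|=O_*(|\xi|^2)$.

\step1 \emph{The energy deficit controls the second moment.} Let $\mathcal S(\rho)=-\iint\log|\xi-\xi'|\,d\rho\,d\rho$. Let $\mathfrak d$ be its value for the uniform disc of radius $a$, minus $\mathcal S(\rho)$. Rescale for a moment to $a=1$. By Riesz rearrangement, a density bounded by $1/\pi$ with mass $m\le1$ has $\mathcal S\le m^2(\frac14-\frac12\log m)\le\frac14$. In particular $\mathfrak d\ge0$.

We claim that, for an absolute $R$ and some $\xi_0$ in the support, the mass $m$ outside $B(\xi_0,R)$ is at most $\mathfrak d$. We may assume $\mathfrak d\le1$. Since $\int\log_-|\xi-\xi'|\,d\rho(\xi')\le\frac12$, we have $\iint\log_+|\xi-\xi'|\,d\rho\,d\rho\le2$. So for large $R$, some disc $B(\xi_0,R/2)$ carries half of the mass.

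Let $\rho'$ be the restriction of $\rho$ to $B(\xi_0,R)$. Outside this disc, the potentials $-\log|\cdot|*\rho$ and $-\log|\cdot|*\rho'$ are at most $\frac12-\frac12\log\frac R2\le-1$. Hence $\mathcal S(\rho)\le\mathcal S(\rho')-2m\le\frac14-2m$, which proves the claim. Scaling back,
\begin{equation}\label{moment}
\int|\xi|^2\,d\rho\lesssim a^2+r^2\mathfrak d .
\end{equation}

\step2 \emph{The deficit stays small.} Differentiate $-\frac\gamma2\mathcal S(\rho)+\int\Re g\,d\rho$ along \eqref{xi}. The first two terms of \eqref{xi} contribute nothing. The term $\partial_tg$ contributes $O_*(\mathcal I)$, and so does $E_1$ after symmetrization. The last term contributes $O_*(a^{24})$, because $\int|\xi-\xi'|^{-1}d\rho(\xi')\lesssim1/a$.

At $t=\nu$ the core arises from the uniform disc by displacements $O(a^{60})$, so $\mathfrak d(\nu)\le a^{24}$. Therefore $\mathfrak d=O_*(\mathcal I+a^{24})$. For large $A_3$, \eqref{moment} now gives $\mathcal I\lesssim a^2$. This proves the claim about the centers.

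\step3 \emph{The support.} Put $\varrho=|\xi|\exp(\Re g/\gamma)=|\xi|(1+O_*(r^2))$. At fixed time, $\varrho$ is constant along the field $\gamma\mathcal K+i\nabla\Re g$. Let $Z=\varrho^6$, so that $|\nabla Z|\lesssim|\xi|^5$ and $|\nabla^2Z|\lesssim|\xi|^4$. Using $\int\xi\,d\rho=0$, we get
\[
\frac{d}{dt}\int Z\,d\rho=\gamma\iint\nabla Z(\xi)\cdot\big[\mathcal K(\xi-\xi')-\mathcal K(\xi)+\nabla\mathcal K(\xi)\xi'\big]\,d\rho\,d\rho+O_*\Big(a^4+r^2\!\int Z\,d\rho\Big).
\]
After symmetrization the integrand is $O(|\xi|^2|\xi'|^2)$. This follows from Taylor's formula when one variable is less than half the other, and from the bound on $\nabla^2Z$ otherwise. So $\int Z\,d\rho=O_*(a^4)$, and the mass outside $B_{r/4}$ is $m=O_*(a^{14/5})$.

For $r/2\le|\xi|\le r$, expand the kernel for the inner mass, and use the density bound for the outer mass. This gives
\[
|\mathcal K*\rho(\xi)-\mathcal K(\xi)|\lesssim\frac{a^2}{r^3}+\frac mr+\frac{\sqrt m}{a}=O_*(a^{2/5}).
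\]
Thus $\frac d{dt}\log\varrho=O_*(a^{1/5})$ for a particle in this annulus. For large $A_3$, no particle can pass from $|\xi|=r/2$ to $|\xi|=3r/4$.
\end{proof}

\section{Values of the parameters}\label{app:par}

The constants are chosen in the following order.
\begin{enumerate}
\item $A_1$ and then $A_2$ are chosen large for Lemmas \ref{lem:jitter} and \ref{lem:shear}, and $A_3$ is chosen large for Lemma \ref{lem:core}.
\item $\kappa$ is so small that every factor $J^C$ hidden in $\la$ is at most $d^{-1/1000}$. This fixes $m_0$.
\item $P$ is so large that \eqref{wsmall} holds, that $d_{k+1}^{1/30}\le\nu_k$, and that the earlier stages give a background and meet the bounds in Lemma \ref{lem:core}. Each of these conditions compares a fixed power of $d_{k+1}$ with a fixed power of $d_k$.
\item $n=\lceil10P/\kappa\rceil$.
\item $d_1$ is small in terms of all of the above and of $\eta$. In particular $n$ and $\log(1/d_k)$ are smaller than any fixed positive power of $J_k$ that we use.
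\end{enumerate}
Up to powers of $J$, the main quantities equal $d^{\,m/40}$ with the following values of $m$.
\[
\begin{array}{c|ccccccccc}
&V&\Lambda&\ell&V^2d&H&H\Lambda^2/\ell&d^2\Lambda/\ell^2&d^2/\ell^2&d/V\\\hline
m&-18&-9&11&4&47&18&49&58&58
\end{array}
\]

\end{document}
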